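\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Non-Weierstrass rational points]
      {Bounds independent of the genus\\ for the number of non-Weierstrass rational points\\
       on hyperelliptic curves}
\author{Claude}
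\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a hyperelliptic curve of genus~$g$ over a number field~$K$
  whose Jacobian has Mordell-Weil rank $r = O(g)$ has only $O(r+1)$ rational points
  other than Weierstrass points. The implied constant depends neither on~$g$ nor on~$K$.
  This replaces Stoll's bound $O_{[K:\Q]}((r+1)g)$, valid for $r \le g-3$,
  by $2g+2+O(r+1)$. The same bound holds for the points in any subgroup of rank
  $r = O(g)$ of the Jacobian in characteristic zero, where it is optimal up to the
  implied constant. The result extends to cyclic covers of the line of prime degree.

  With no condition on the rank, we deduce that there are $O(2^r)$
  non-Weierstrass rational points, with an absolute implied constant.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Let $C$ be a curve of genus $g \ge 2$ over a number field~$K$, with Jacobian~$J$.
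The set $C(K)$ is finite by Faltings' theorem~\cite{Fal83}, and one would like to know how
large it can be in terms of~$g$ and the rank~$r$ of~$J(K)$. By carrying out the method of
Chabauty and Coleman~\cite{Col85} on $p$-adic annuli, Stoll~\cite[Theorems 8.1 and~9.1]{Sto19}
proved that
\begin{equation} \label{E:Stoll}
  \#C(K) \ll_{[K:\Q]} (r+1) g \qquad \text{if $C$ is hyperelliptic and $r \le g-3$;}
\end{equation}
for $K = \Q$ his bound is $8rg + 33(g-1) + 1$. Katz, Rabinoff and
Zureick-Brown~\cite{KRZB16} treated all curves with $r \le g-3$ and obtained
$84g^2 - 98g + 28$ over~$\Q$. Dimitrov, Gao and Habegger~\cite{DGH21} and
K\"uhne~\cite{Kuh21} removed both the condition on the rank and the dependence on the field.
Their theorem was made explicit by Yu, Yuan and Zhou~\cite[Theorem~1.2]{YYZ26}: over any field~$k$
of characteristic zero, for $P_0 \in C(k)$ and a subgroup $\Gamma \subset J(k)$ of rank~$r$,
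\begin{equation} \label{E:YYZ}
  \#\{P \in C(k) : [P-P_0] \in \Gamma\}
    \le 10^{13} g^8 \min\Bigl\{1 + \frac{5}{4\sqrt g},\; 1 + \frac{3 \log g}{g}\Bigr\}^r .
\end{equation}

In the other direction, Stoll observes that the Weierstrass points of a hyperelliptic curve,
together with $r$ pairs of conjugate points, give $2g + 2 + 2r$ points in a group of
rank at most~$r$. He asks whether $g + r$ is the true order of
magnitude~\cite[Question~2.6]{Sto19}. In this example the genus enters only through the
Weierstrass points. Our main result says that this is always so, in a range of ranks that
contains the range of~\eqref{E:Stoll}.

\begin{theorem}[Theorem~\ref{T:main} for $p = 2$] \label{T:intro1}
  For every $A \ge 1$ there is a constant~$c(A)$ with the following property.
  Let $C$ be a hyperelliptic curve of genus $g \ge 2$ over a field~$k$ of characteristic zero,
  let $P_0 \in C(k)$, and let $\Gamma \subset J(k)$ be a subgroup of rank $r \le Ag$.
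  Then at most $c(A)(r+1)$ non-Weierstrass points $P \in C(k)$ satisfy $[P-P_0] \in \Gamma$.
  In particular,
  \[ \#\{P \in C(k) : [P-P_0] \in \Gamma\} \le 2g + 2 + c(A)(r+1) \,. \]
\end{theorem}

By Stoll's example, only the constant~$c(A)$ can be improved. For instance, when $r = o(g)$
the largest possible number of points is $(2 + o(1))g$. Combining the theorem
with~\eqref{E:YYZ}, we obtain a bound in terms of the rank alone.

\begin{theorem}[see Theorem~\ref{T:ratpts}] \label{T:intro2}
  There is an absolute constant~$c$ such that a hyperelliptic curve of genus $g \ge 2$ and
  Mordell-Weil rank~$r$ over any number field has at most $c \cdot 2^r$ non-Weierstrass
  rational points, and at most $c\,(r+1)$ such points if $r \le g$.
\end{theorem}

We have not computed the constants. They are large, so for small genus over~$\Q$ Stoll's
explicit bound remains numerically better. We also do not determine the best coefficient of~$r$;
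see Question~\ref{Q:sharp}.

The proof uses heights instead of $p$-adic integration. On a hyperelliptic curve, the local
height pairing with a point~$P$ is a harmonic function that changes sign under the involution.
Its absolute value therefore lives on~$\PP^1$, where it is subharmonic away from the image
of~$P$ and vanishes at the branch points. This lets us compare the N\'eron-Tate pairing with the
logarithmic energy of measures on~$\PP^1$, to which the product formula applies.
There are four steps.
\begin{enumerate}[1.]\addtolength{\itemsep}{1mm}
  \item We bound the absolute value of the height pairing in terms of an energy pairing and
        a height~$\Delta$ of the set of branch points (Proposition~\ref{P:pairing}).
  \item We show that $m$ non-Weierstrass points have average height $\gg m\Delta$, for all $m$
        between an absolute constant and~$2g+2$ (Proposition~\ref{P:small}).
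  \item We deduce that points of comparable height are nearly orthogonal on average
        (Proposition~\ref{P:window}). This accounts for all points of height up
        to~$g^{O(1)}\Delta$.
  \item For the remaining points we prove a Vojta inequality for $m$ points with thresholds
        polynomial in~$g$ (Proposition~\ref{P:Vojta}). The case $m = 2$ would suffice
        when $r/g$ is small; larger $m$ are needed to reach $r \le Ag$.
\end{enumerate}

The division of the points according to height goes back to Mumford~\cite{Mum65} and
Vojta~\cite{Voj91}. Energies on~$\PP^1$ and their regularization are taken from Favre and
Rivera-Letelier~\cite{FRL06}; they were applied to uniformity questions in genus~$2$ by DeMarco,
Krieger and Ye~\cite{DKY20}. Local heights on covers of the line were studied by potential theory
by de~Jong~\cite{dJ12}, and over~$\C$ the absolute value mentioned above is the Green function of
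Stahl's extremal domain~\cite{Sta85}. Summing Green functions over pairs of small points is the
method of Looper, Silverman and Wilms~\cite{LSW21} and of~\cite{YYZ26}. Step~4 combines
Faltings' ampleness argument~\cite{Fal91} with Yuan's construction of small
sections~\cite{Yua25}; a two-point inequality with polynomial thresholds is proved in~\cite{YYZ26}.

Section~\ref{S:notation} fixes notation. The four steps occupy Sections \ref{S:pairing}
to~\ref{S:Vojta}. Since it takes no extra work, we carry them out for cyclic covers of any prime
degree. The main theorem is proved in Section~\ref{S:main} and applied to rational points in
Section~\ref{S:ratpts}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Notation} \label{S:notation}

The following notation is in force up to the end of Section~\ref{S:Vojta}.

Let $p$ be a prime and let $x \colon C \to \PP^1$ be a cyclic cover of degree~$p$ over~$\Qbar$,
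with group~$\mu_p$. The hyperelliptic case is $p = 2$.
\emph{Implied constants depend only on~$p$}, unless a subscript indicates otherwise.
Let $B$ be the set of branch points and $n = \#B$, so that $2g = (p-1)(n-2)$. We assume $n \ge 6$.
We choose $x$ so that $\infty \notin B$ and $B$ contains $0$, $1$ and one of
$2, \ldots, n$. (For three given branch points, these $n-1$ normalizations put~$\infty$ at
distinct other points, so one of them works.) Then $C$ has an equation
$y^p = \prod_{b \in B} (x-b)^{e_b}$ with $p \nmid e_b$.

We fix a finite set $\Sigma \subset C(\Qbar)$ on which $x$ is injective and takes no value in
$B \cup \{\infty\}$, and a number field~$K$ over which all our objects are defined.
The absolute values $|\cdot|_v$ of~$K$ extend the usual ones on~$\Q$, and $\sum_v$ always denotes
the sum over all places with weights $[K_v:\Q_v]/[K:\Q]$. We set $\epsilon_v = 1$ for infinite~$v$
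and $\epsilon_v = 0$ for finite~$v$; thus $\sum_v \epsilon_v = 1$. The absolute logarithmic Weil
height is~$h$. Adelic line bundles are as in~\cite{Zha95}, and their heights and intersection
numbers are divided by~$[K:\Q]$.

At an infinite place we work on Riemann surfaces, and at a finite place on Berkovich curves
over~$\C_v$, with the potential theory of~\cite{BR10,Thu05}. Given a coordinate~$z$ on~$\PP^1$,
the energy pairing of two measures is
\[ [\mu, \mu'] = -\iint \log|z - z'|_v \, d\mu(z)\, d\mu'(z') \,, \]
where $|z-z'|_v$ means the Hsia kernel if $v$ is finite. Points are identified with Dirac
measures. This pairing is positive semidefinite on real linear combinations of total mass zero of
probability measures with continuous potentials~\cite[\S2 and~\S4]{FRL06}; for such a combination
we write $\|\mu\|^2 = [\mu,\mu]$. We let $\omega_{b,t}$ be the uniform probability measure on the
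circle $|z-b|_v = t$ if $v$ is infinite, and the Dirac measure at the Berkovich point of the disk
$|z-b|_v \le t$ if $v$ is finite. In both cases $[\omega_{b,t}, z] = -\log\max\{|z-b|_v, t\}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The height pairing and energies on the line} \label{S:pairing}

We first recall the local decomposition of the N\'eron-Tate pairing.
Let $W$ be a ramification point and $\iota(P) = [P-W] \in J$. Then
$\sum_{\tau \in \mu_p} \iota(\tau P) = 0$. Let $\bar\Theta$ be a symmetric ample line bundle
giving the principal polarization of~$J$, with its canonical adelic metric. On $C \times C$ put
\[ \bar\calP = p \cdot (\iota \times \iota)^*
     \bigl((\pr_1 + \pr_2)^* \bar\Theta - \pr_1^* \bar\Theta - \pr_2^* \bar\Theta\bigr), \qquad
   \langle P, Q \rangle = \frac{h_{\bar\calP}(P,Q)}{p-1}, \qquad H(P) = \langle P, P \rangle \,.
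\]
So $H(P) = \frac{2p}{p-1} h_{\bar\Theta}(\iota(P))$, and $\langle P,Q \rangle$ is the corresponding
Euclidean inner product of $\iota(P)$ and~$\iota(Q)$ in $J(\Qbar) \otimes \R$. For points of
positive height we write $\cos(P,Q) = \langle P,Q \rangle/\sqrt{H(P)H(Q)}$.

If $\Lambda_\tau$ is the graph of~$\tau$, then $\calP$ is the class of
$p(W \times C + C \times W - \Lambda_1)$. Hence it has a rational section~$\sigma$ with divisor
$\sum_\tau \Lambda_\tau - p\Lambda_1$. Put $u_v = \frac{1}{p-1} \log\|\sigma\|_v$.
The metrized Poincar\'e bundle is bilinear, so the norm of~$\sigma$ under~$\mu_p$ acting on one
variable is a nowhere vanishing section of the trivial metrized bundle, that is, a constant.
The constants for the two variables have the same absolute values, as one sees by taking the
norm in both. After scaling~$\sigma$ we therefore have
\begin{equation} \label{E:trace}
  \sum_\tau u_v(\tau P, Q) = \sum_\tau u_v(P, \tau Q) = 0 \,.
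\end{equation}
Canonical metrics on line bundles of degree zero are flat (see~\cite{Zha93,Thu05} for finite
places). So \emph{the logarithm of the norm of a nowhere vanishing local section of~$\calP$ is
harmonic in each variable}. In particular, if $x(P) \notin B \cup \{\infty\}$, then $u_v(P,\cdot)$
is harmonic outside the fiber of~$P$, and $u_v(P,Q) + \log|x(P)-x(Q)|_v$ is harmonic near $Q = P$.
Let $\rho_v(P)$ be the value of the latter function at~$P$. Computing heights with the sections
$\sigma$ and $(x_1-x_2)^{p-1}\sigma$ gives
\begin{equation} \label{E:Neron}
  \langle P,Q \rangle = -\sum_v u_v(P,Q) \quad \text{if $x(P) \ne x(Q)$}, \qquad
  H(P) = -\sum_v \rho_v(P) \,.
\end{equation}

For each place~$v$ we now choose a coordinate~$z$ on~$\PP^1_{\C_v}$ that is finite on
$B \cup x(\Sigma)$ and satisfies
\begin{equation} \label{E:coord}
  \diam B \le (8n)^{\epsilon_v}, \quad
  \text{and three points of~$B$ have mutual distances $\ge 6^{-\epsilon_v}$.}
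\end{equation}
For almost all~$v$ we can and do take $z = x$. For the others, take a coordinate~$w$ that sends
three branch points to $0, 1, \infty$, and put $z = 1/(w-a)$ with $a \notin w(x(\Sigma))$.
For finite~$v$ let $a$ be a unit whose residue class contains no point of~$w(B)$; for infinite~$v$
let $a \in [2,3]$ be at distance at least~$1/(4n)$ from~$w(B)$. In local computations we use~$z$, we
write $P$ also for $z(x(P))$, and we often omit~$v$.

For $b \in B$ put
\[ t_b = 3^{-\epsilon_v} \min_{b' \ne b} |b-b'|, \qquad \omega_b = \omega_{b,t_b}, \qquad
   \omega = \frac1n \sum_b \omega_b \,.
\]
The disks $D_b = \{|z-b| < t_b\}$ are disjoint, and $[\omega_b,\omega_{b'}] = [b,b']$ for
$b \ne b'$. With sums taken over ordered pairs, define
\begin{align}
  \Delta_v &= [\omega,\omega] - \frac{1}{n(n-1)} \sum_{b \ne b'} [b,b']
            = \frac{1}{n^2(n-1)} \sum_{b \ne b'} \log\frac{|b-b'|}{t_b} \,, \label{E:Delta} \\
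  G_v(P,Q) &= [P,Q] - \frac1n \sum_b \bigl([P,b] + [Q,b]\bigr)
               + \frac{1}{n(n-1)} \sum_{b \ne b'} [b,b'] \,, \nonumber \\
  \lambda_v(P) &= \lim_{Q \to P} \bigl(G_v(P,Q) - u_v(P,Q)\bigr) \,. \nonumber
\end{align}
Each logarithm in~\eqref{E:Delta} is at least $\epsilon_v \log 3$, so
\[ \Delta := \sum_v \Delta_v \ge 1/n \,. \]
A change of coordinate adds an expression $\varphi(z) + \varphi(z')$ to $[z,z']$ and so does not
affect~$G_v$. Using the coordinate~$x$, the product formula and~\eqref{E:Neron}, we find for
distinct $P, Q \in \Sigma$ that
\begin{equation} \label{E:sums}
  \sum_v G_v(P,Q) = 0 \qquad\text{and}\qquad \sum_v \lambda_v(P) = H(P) \,.
\end{equation}

For $P \in \Sigma$ define a function~$U_P$ on the analytic projective line by
\[ U_P(x(Q)) = (p-1) \max_\tau \bigl(-u_v(P,\tau Q)\bigr) \,. \]
By~\eqref{E:trace} we have $U_P(x(Q)) \ge |u_v(P,Q)|$, with equality if $p = 2$, and $U_P$
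vanishes at every point that has only one preimage, in particular on~$B$.
A maximum of harmonic functions is subharmonic, and subharmonicity descends along~$x$.
So $U_P$ is continuous and subharmonic away from~$P$, and the same holds for
$U_P + \log|z-P|$ near~$P$. Hence
\begin{equation} \label{E:Riesz}
  U_P(z) = [P,z] - [\nu_P,z] + c_P
\end{equation}
for a constant~$c_P$ and a probability measure~$\nu_P$ with continuous potential. We put
\[ \xi_P = \nu_P - \omega, \qquad \ell_b(P) = \int \log^+\frac{t_b}{|z-b|} \, d\nu_P(z), \qquad
   \ell_v(P) = \sum_b \ell_b(P) \,.
\]
From $U_P(b) = 0$ we get
\begin{equation} \label{E:nuomega}
  [\nu_P,\omega_b] = [P,b] + c_P - \ell_b(P) \,.
\end{equation}

\begin{lemma} \label{L:energy}
  For distinct $P, Q \in \Sigma$ we have at each place
  \begin{align*}
    [\xi_P,\xi_Q] + |u_v(P,Q)| &\le G_v(P,Q) + \Delta_v + \bigl(\ell_v(P) + \ell_v(Q)\bigr)/n \,, \\
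    \|\xi_P\|^2 &\le \lambda_v(P) + \Delta_v + 2\ell_v(P)/n \,.
  \end{align*}
\end{lemma}

\begin{proof}
  Two applications of~\eqref{E:Riesz} give
  $[\nu_P,\nu_Q] = [P,Q] - U_P(Q) - \int U_Q \, d\nu_P + c_P + c_Q$.
  Together with \eqref{E:nuomega} and~\eqref{E:Delta}, this yields
  \[ [\xi_P,\xi_Q] = G_v(P,Q) - U_P(Q) - \int U_Q \, d\nu_P + \Delta_v
                      + \frac{\ell_v(P) + \ell_v(Q)}{n} \,.
  \]
  The same holds for $Q = P$ if $G_v(P,Q) - U_P(Q)$ is read as a limit.
  Now use $U_Q \ge 0$ and $U_P \ge |u_v(P,\cdot)|$.
\end{proof}

\begin{lemma} \label{L:ell}
  We have $\ell_b(P) \ge \log^+(t_b/|P-b|)$ and $\ell_v(P) \le \|\xi_P\|^2 + O(\epsilon_v)$.
\end{lemma}

\begin{proof}
  For $0 < t \le t_b$ let $I_b(t) = \int U_P \, d\omega_{b,t} \ge 0$.
  By~\eqref{E:Riesz} and $U_P(b) = 0$,
  \begin{equation} \label{E:Jensen}
    I_b(t) = \int \log^+\frac{t}{|z-b|} \, d\nu_P(z) - \log^+\frac{t}{|P-b|} \,,
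  \end{equation}
  which gives the first assertion. Let $\chi_b = 1$ if $P \in D_b$ and $\chi_b = 0$ otherwise.
  We claim that
  \begin{equation} \label{E:Ib}
    I_b(t) \ll \epsilon_v \bigl(\nu_P(D_b) + \chi_b\bigr) \,.
  \end{equation}
  By continuity we may assume $t < t_b$. Let $v$ be finite. If the point supporting~$\omega_{b,t}$
  had $p$ preimages, the cover would split near it. Then
  $\log\prod_{b'} |z-b'|^{e_{b'}}$ would have slope divisible by~$p$ as a function of~$\log t$,
  whereas this slope is~$e_b$. So there is one preimage, and $I_b(t) = 0$.

  Let $v$ be infinite. The preimage of~$D_b$ is a disk with coordinate $w = (z-b)^{1/p}$.
  On it we write $u_v(P,\cdot) = u' + u''$, where $u' = 0$ if $\chi_b = 0$, and otherwise
  \[ u' = \frac{1}{p-1}\bigl(\log|w^p - w(P)^p| - p \log|w - w(P)|\bigr) \,. \]
  Then $u''$ is harmonic and $u''(0) = 0$. The mean of~$|u'|$ over any circle centered at~$0$
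  is~$O(1)$, since $\log|w-a| - \log\max\{|w|,|a|\}$ has mean square at most~$\pi^2/12$ there.
  By Poisson's formula, for $\theta \le \frac12$ the maximum of~$|u''|$ on $|w| = \theta R$ is at
  most $4\theta$ times its mean on $|w| = R$. The mean of~$U_P$ over a circle lies between the
  mean of~$|u_v(P,\cdot)|$ over its preimage and $p^2$ times that mean. With $\theta = 1/(8p^2)$ we
  obtain $I_b(\theta^p t) \le \frac12 I_b(t) + O(\chi_b)$. On the other hand,
  $I_b(t) - I_b(\theta^p t) \le \nu_P(D_b) \log\theta^{-p}$ by~\eqref{E:Jensen}.
  This proves~\eqref{E:Ib}.

  Since the disks are disjoint, it follows that $\ell_v(P) = \ell' + O(\epsilon_v)$, where
  $\ell' = \log(t_b/|P-b|)$ if $P$ lies in some~$D_b$, and $\ell' = 0$ otherwise. In the first case
  let $s = \omega_{b,|P-b|} - \omega_b$. Then $\|s\|^2 = [P,s] = \ell'$ and $[\omega,s] = 0$.
  So $[\xi_P,s] = \ell' + O(\epsilon_v)$ by \eqref{E:Riesz} and~\eqref{E:Ib}, and
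  $0 \le \|\xi_P - s\|^2 = \|\xi_P\|^2 - \ell' + O(\epsilon_v)$.
\end{proof}

All quantities in these two lemmas vanish for almost all~$v$. We write
$\ell(P) = \sum_v \ell_v(P)$ and $\Xi(P,Q) = \sum_v [\xi_P,\xi_Q]$.

\begin{proposition} \label{P:pairing}
  The kernel~$\Xi$ on~$\Sigma$ is positive semidefinite. With $\eta(P) = \Delta/2 + \ell(P)/n$,
  we have for distinct $P, Q \in \Sigma$
  \[ |\langle P,Q \rangle| \le \eta(P) + \eta(Q) - \Xi(P,Q) \qquad\text{and}\qquad
     \Xi(P,P) \le H(P) + 2\eta(P) \,.
  \]
  Moreover, $\ell(P) \ll H(P) + \Delta + 1$, $\;\eta(P) \ll \Delta + H(P)/n$, and
  $\Xi(P,P) \ll H(P) + \Delta$.
\end{proposition}

\begin{proof}
  The energy pairings are positive semidefinite. For the displayed inequalities, sum
  Lemma~\ref{L:energy} over~$v$ and use \eqref{E:Neron} and~\eqref{E:sums}.
  Lemma~\ref{L:ell} then gives $(1 - 2/n)\ell(P) \le H(P) + \Delta + O(1)$.
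  The rest follows because $\Delta \ge 1/n$.
\end{proof}

In Section~\ref{S:Vojta} we need a rough comparison with the Weil height. For $P \in C(K)$ with
$x(P) \notin B \cup \{\infty\}$, put
\[ R_v(P) = c_v \min\bigl\{1, \min_b |x(P)-b|_v\bigr\} \,, \]
where $c_v = \frac12$ for infinite~$v$ and $c_v = |p|_v^2$ for finite~$v$. The binomial series
shows that the cover splits over the disk $|x - x(P)|_v < R_v(P)$.

\begin{lemma} \label{L:naive}
  For such~$P$, also after enlarging~$K$, we have
  \[ H(P) \le -\sum_v \log R_v(P) \le n\,h(x(P)) + O(n^4\Delta) \,. \]
  If $P \in \Sigma$, then also $n\,h(x(P)) \ll H(P) + n^4\Delta$.
\end{lemma}

\begin{proof}
  For distinct branch points $b_1, \ldots, b_4$ we have, in the local coordinate,
  \[ \log\Bigl|\frac{(b_1-b_3)(b_2-b_4)}{(b_1-b_4)(b_2-b_3)}\Bigr|
       \le \log\frac{|b_1-b_3|}{t_{b_1}} + \log\frac{|b_2-b_4|}{t_{b_2}} \le n^3\Delta_v \,.
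  \]
  So cross ratios of branch points have height at most~$n^3\Delta$. By our normalization of~$x$,
  this gives $h(b) \ll n^3\Delta$ for all $b \in B$. The second inequality follows, since
  $-\sum_v \log R_v(P) \le \sum_b h(x(P)-b) + O(1)$.

  Let $R < R_v(P)$, and let $\omega^\tau$ be the lift of~$\omega_{x(P),R}$ (for the coordinate~$x$)
  to the disk around~$\tau P$. In each of these $p$ disks, replace the singular term
  $\log|x-x(P)|$ of $u_v(P,\cdot)$ by $\log\max\{|x-x(P)|, R\}$. The result is a potential of the
  measure $\omega^1 - \frac{1}{p-1}\sum_{\tau \ne 1} \omega^\tau$ on~$C$. Its integral against
  this measure is a Dirichlet energy, hence nonnegative, and by~\eqref{E:trace} it equals
  $\frac{p}{p-1}(\rho_v(P) - \log R)$. So $\rho_v(P) \ge \log R_v(P)$, which gives the first inequality.

  Finally, let $P \in \Sigma$ and let $b, b', b'' \in B$ be distinct. The triangle inequality
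  and Lemma~\ref{L:ell} give
  \[ \log^+\Bigl|\frac{(P-b')(b-b'')}{(P-b)(b'-b'')}\Bigr|
       \le \ell_b(P) + \log\frac{|b-b'|}{t_b} + \log\frac{|b-b''|}{t_{b''}} + \epsilon_v \log 2 \,.
  \]
  This cross ratio has height $h(x(P)) + O(n^3\Delta)$. Summing over $v$ and~$b$, we get
  $n\,h(x(P)) \le \ell(P) + O(n^4\Delta)$, and Proposition~\ref{P:pairing} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Points of small height} \label{S:small}

The aim of this section is the following lower bound.

\begin{proposition} \label{P:small}
  There is $m_0$, depending only on~$p$, such that every subset $X \subset \Sigma$ with
  $m$ elements, where $m_0 \le m \le n$, satisfies
  \[ \frac1m \sum_{P \in X} H(P) \gg m\Delta + \log m \,. \]
\end{proposition}

The idea is as follows. At a place where $X$ is distributed very differently from~$B$, the sum
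of the $G_v(P,Q)$ is large; this cannot happen often, by~\eqref{E:sums}. At the other places we
can match $X$ with nearby branch points, and the vanishing of~$U_P$ on~$B$ then forces
$\|\xi_P\|$ to be large on average.

We fix~$v$ and regard $Z = B \cup X$ as a subset of~$\C_v$ via the local coordinate.
To treat all places alike we use random dyadic grids, a device familiar from~\cite{Aro98}.

\begin{lemma} \label{L:grid}
  There are an absolute constant~$c_0$ and a random ultrametric~$\delta$ on~$Z$ such that
  \begin{enumerate}[\upshape(1)]
    \item $\delta(z,z') \ge |z-z'|$ and $\EE \log\delta(z,z') = \log|z-z'| + c_0\epsilon_v$
          for $z \ne z'$;
    \item $\EE \log\diam_\delta B \le \log\diam B + O(\epsilon_v)$;
    \item if $v$ is infinite, each closed $\delta$-ball of radius~$2t$ is a union of at most
          four closed $\delta$-balls of radius~$t$.
  \end{enumerate}
\end{lemma}

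\begin{proof}
  For finite~$v$ take $\delta(z,z') = |z-z'|$. For infinite~$v$, take nested square grids in~$\C$
  of side lengths~$2^i$, $i \in \mathbb{Z}$, each translated uniformly at random subject to the
  nesting. Rotate them by a uniform angle and dilate them by~$2^a$, with $a$ uniform in~$[0,1)$.
  The law of this system of squares is invariant under all maps $z \mapsto \alpha z + \beta$.
  Let $\delta(z,z')$ be the diameter of the smallest square containing $z$ and~$z'$.
  Then (3) is clear, and the law of $\delta(z,z')/|z-z'| \ge 1$ does not depend on the pair.
  For any finite set~$Y$, the probability that $\diam_\delta Y > t \diam Y$ is~$O(1/t)$.
  This gives (1) and~(2).
\end{proof}

For a function~$f$ on subsets of~$Z$ we write
\[ \int f = \int_0^\infty \sum_D f(D) \, \frac{dt}{t} \,, \]
where $D$ runs through the distinct closed $\delta$-balls of radius~$t$ in~$Z$. Given~$D$, put
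\[ l = \#(D \cap X), \qquad k = \#(D \cap B), \qquad w = mk/n \,. \]
If real numbers $c_{zz'}$ (for $z \ne z'$) have sum zero, then
\begin{equation} \label{E:layer0}
  -\sum c_{zz'} \log\delta(z,z') = \int \sum_{z,z' \in D} c_{zz'} \,.
\end{equation}
More generally, suppose that the $c_{zz'}$ and further numbers $c_b \ge 0$ have total sum zero.
By Lemma~\ref{L:grid}\,(1),
$-\log t_b \le \EE \max_{b' \ne b}(-\log\delta(b,b')) + (c_0 + \log 3)\epsilon_v$. Therefore
\begin{equation} \label{E:layer}
  \sum c_{zz'} [z,z'] - \sum c_b \log t_b
    \le \EE \int \Bigl(\sum_{z,z' \in D} c_{zz'} + 1_{k \ge 2} \sum_{b \in D} c_b\Bigr)
         + \epsilon_v \log 3 \sum c_b \,,
\end{equation}
with equality if all $c_b$ vanish. A ball with $k = n-1$ contains two of the three points
in~\eqref{E:coord}, and its radius is less than $\diam_\delta B$. So
\begin{equation} \label{E:top}
  \EE \int 1_{k = n-1} \ll \epsilon_v \log n \,.
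\end{equation}

We will integrate the following three functions of~$D$:
\begin{align*}
  E &= l(l-1) - 2(m-1)\frac{lk}{n} + m(m-1)\frac{k(k-1)}{n(n-1)} \,, \\
  M &= \min\{l,w\} - lw/m \,, \\
  S &= 1_{2 \le k \le n-2} \cdot \min\{w,\, w^2,\, m-w,\, (m-w)^2\} \,.
\end{align*}

\begin{lemma} \label{L:EMS}
  If $64 \le m \le n$, then $S \le 4E + 256M$.
\end{lemma}

\begin{proof}
  We have $M \ge 0$ and
  \[ E = \frac{m-1}{m}(l-w)^2 - l\Bigl(1 - \frac lm\Bigr) - \frac{m-1}{n-1}\,w\Bigl(1 - \frac wm\Bigr)
       \ge \frac12 (l-w)^2 - l - w \,.
  \]
  All three functions are invariant under $(l,k) \mapsto (m-l,n-k)$, so we may assume $w \le m/2$.
  If $l > 3m/4$, then $E \ge m^2/32 - 3m/2 \ge m/2 \ge S$. Otherwise $M \ge \mu/4$, where
  $\mu = \min\{l,w\}$, and it is enough to show $E \ge S/4 - 16\mu$.

  The last term in the definition of~$E$ is at least~$S/4$, so $E \ge S/4 - 2lw$.
  This settles the case $\max\{l,w\} \le 8$. In the remaining case put $e = |l-w|$, so that
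  $E \ge e^2/2 - e - 2\mu$ and $S \le \mu + e$. If $e \ge 4$, then $E \ge e - 2\mu \ge S - 3\mu$.
  If $e < 4$, then $\mu > e$ and $E \ge -3\mu \ge S - 5\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:small}]
  Assume $64 \le m \le n$. We keep~$v$ fixed and write $\mathbf E$, $\mathbf M$, $\mathbf S$ for
  the expectations of $\int E$, $\int M$, $\int S$. By the case of equality in~\eqref{E:layer},
  $\mathbf E = \sum G_v(P,Q)$, summed over ordered pairs of distinct points of~$X$.
  Put $Y_v = \sum_{P \in X} \|\xi_P\|^2$.

  \emph{An upper bound for~$\mathbf S$.}
  Call a family $\gamma_{Pb} \ge 0$ ($P \in X$, $b \in B$) a \emph{matching} if
  $\sum_b \gamma_{Pb} = 1$ and $\sum_P \gamma_{Pb} = m/n$. Given a matching, put
  $s_P = \sum_b (\gamma_{Pb} - 1/n)\,\omega_b$. These measures have mass zero, and $\sum_P s_P = 0$.
  For a ball~$D$, the $m$ numbers $\gamma_P(D) = \sum_{b \in D} \gamma_{Pb}$ lie in~$[0,1]$ and have
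  sum~$w$ and mean~$k/n$. So $\sum_P (\gamma_P(D) - k/n)^2$ is at most $\min\{w,w^2\}$, and likewise at
  most $\min\{m-w,(m-w)^2\}$. Apply~\eqref{E:layer} to each~$\|s_P\|^2$. Using~\eqref{E:top} and
  $\sum_{P,b} (\gamma_{Pb} - 1/n)^2 \le m$, we obtain for \emph{every} matching
  \begin{equation} \label{E:sP}
    \sum_P \|s_P\|^2 \le \mathbf S + O(\epsilon_v m) \,.
  \end{equation}

  Now we choose a matching that depends on~$\delta$. Give each $P$ the mass~$1$ and each $b$ the
  mass~$m/n$. Go through the balls in increasing order, and within each ball match as much of the
  remaining mass as possible. Then $\sum_{P,b \in D} \gamma_{Pb} = \min\{l,w\}$ for every ball~$D$.
  By~\eqref{E:layer0}, $-\sum (\gamma_{Pb} - 1/n)\log\delta(P,b) = \int M$.
  We apply the inequality of Lemma~\ref{L:grid}\,(1) to the terms with~$\gamma_{Pb}$ and the equality
  to the terms with~$1/n$. With~\eqref{E:nuomega} this gives
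  \[ \EE \sum_P [\xi_P,s_P]
       = \EE \sum_{P,b} \Bigl(\gamma_{Pb} - \frac1n\Bigr)\bigl([P,b] - \ell_b(P)\bigr)
       \ge \mathbf M - c_0\epsilon_v m - \sum_P \ell_v(P) \,.
  \]
  Since $[\xi_P,s_P] \le 128\|\xi_P\|^2 + \|s_P\|^2/512$, Lemma~\ref{L:ell} and~\eqref{E:sP} show that
  $\mathbf M \le 129\,Y_v + \mathbf S/512 + O(\epsilon_v m)$. By Lemma~\ref{L:EMS},
  \begin{equation} \label{E:Supper}
    \mathbf S \le 8\mathbf E + O(Y_v + \epsilon_v m) \,.
  \end{equation}

  \emph{Two lower bounds for~$\mathbf S$.}
  Applying~\eqref{E:layer} to~\eqref{E:Delta}, we get
  \[ m^2\Delta_v \le \EE \int 1_{k \ge 2}\,\frac{m^2}{n^2}\,\frac{k(n-k)}{n-1} + O(\epsilon_v m) \,. \]
  For $2 \le k \le n-1$ the integrand is at most $\frac mn \min\{w,m-w\}$, and
  $\frac mn \le \min\{1,w,m-w\}$. Using~\eqref{E:top} again, we conclude that
  \begin{equation} \label{E:Slower1}
    m^2\Delta_v \le \mathbf S + O(\epsilon_v m) \,.
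  \end{equation}
  Next let $v$ be infinite. Let $t_0$ be the least radius of a ball~$D_0$ with $k > n/2$, and let
  $i = \lfloor \log_4(m/8) \rfloor$. For $2^{-i}t_0 \le t < t_0$, the ball~$D_0$ is a union of at most
  $m/8$ balls of radius~$t$, each with $k \le n/2$. Those with $k < 2n/m$ contain at most $n/4$ branch
  points in total. The others have $S = w$, so their values of~$S$ add up to at least~$m/4$. Hence
  \begin{equation} \label{E:Slower2}
    \mathbf S \ge \frac{m}{4}\, i \log 2 \ge \frac m8 \log\frac{m}{32} \,.
  \end{equation}

  By \eqref{E:Supper}, \eqref{E:Slower1} and~\eqref{E:Slower2}, we have at every place
  \[ m^2\Delta_v + \tfrac18 \epsilon_v m \log m \le 16 \sum_{P \ne Q} G_v(P,Q) + O(Y_v + \epsilon_v m) \,. \]
  When we sum over~$v$, the first term on the right disappears by~\eqref{E:sums}.
  Proposition~\ref{P:pairing} leaves us with
  \[ m^2\Delta + m\log m \ll \sum_{P \in X} H(P) + m\Delta + m \,. \]
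  For $m \ge m_0$ the last two terms are absorbed by the left hand side.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Points of comparable height} \label{S:window}

The next result takes the place of Mumford's gap principle. It holds only on average, but it
does not require the heights to be large.

\begin{proposition} \label{P:window}
  Assume $n \ge m_0$. Let $t > 0$ and let $X \subset \Sigma$ be a set of $N$ points with
  $t \le H(P) \le t\sqrt n$. Then
  \[ \sum_{P,Q \in X} \cos^2(P,Q) \ll N + n^{-9/8} N^2 \,. \]
\end{proposition}

\begin{proof}
  Number the points by increasing height. By Proposition~\ref{P:small}, the $i$th point has height
  $\gg \min\{i,n\}\Delta$ if $i \ge m_0$. Removing the first $m_0$ points changes the sum by~$O(N)$.
  For the remaining ones,
  \[ \sum_P \frac{\Delta}{H(P)} \ll \log(2N) + \frac Nn \,. \]
  Consider the column vectors $\mathbf a = (H(P)^{-1/2})_P$ and $\mathbf b = (\eta(P)H(P)^{-1/2})_P$.
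  Since $\eta(P) \ll \Delta + H(P)/n$, we have
  \[ \Lambda := 2|\mathbf a|\,|\mathbf b|
       \ll \Delta|\mathbf a|^2 + \frac{|\mathbf a|}{n}\Bigl(\sum_P H(P)\Bigr)^{1/2}
       \ll \log(2N) + n^{-3/4}N \,.
  \]
  Let $T$ be the symmetric matrix with zero diagonal and off-diagonal entries
  \[ T_{PQ} = \frac{\eta(P) + \eta(Q) - \Xi(P,Q)}{\sqrt{H(P)H(Q)}} \,. \]
  Proposition~\ref{P:pairing} shows that $T_{PQ} \ge |\cos(P,Q)|$ for $P \ne Q$, and that
  $I + \mathbf a\mathbf b^\top + \mathbf b\mathbf a^\top - T$ is positive semidefinite: it is the matrix
  $\bigl(\Xi(P,Q)/\sqrt{H(P)H(Q)}\bigr)$ plus a nonnegative diagonal matrix.
  Now $\mathbf a\mathbf b^\top + \mathbf b\mathbf a^\top$ has at most one positive eigenvalue, which is
  at most~$\Lambda$. So the largest of the eigenvalues~$\theta_i$ of~$T$ is at most $1 + \Lambda$, and
  all others are at most~$1$.

  The entries of~$T$ are nonnegative, so $\sum \theta_i^3 \ge 0$; also $\sum \theta_i = 0$. Therefore
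  \[ \sum |\theta_i| \le 2(N + \Lambda) \ll N, \qquad
     \sum |\theta_i|^3 \le 2\bigl(N + (1+\Lambda)^3\bigr) \ll N + n^{-9/4}N^3 \,.
  \]
  By Cauchy-Schwarz, $\sum_{P,Q} T_{PQ}^2 = \sum \theta_i^2 \ll N + n^{-9/8}N^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A Vojta inequality for many points} \label{S:Vojta}

Vojta's inequality bounds the cosine of two points of very different large heights by
about~$1/\sqrt g$. With $m$ points we gain a factor~$\sqrt m$ on average.

\begin{proposition} \label{P:Vojta}
  For each $m \ge 2$ there is $\kappa = \kappa(p,m)$ with the following property.
  If $g \ge m$ and $P_1, \ldots, P_m \in \Sigma$ satisfy $H(P_1) \ge n^\kappa\Delta$ and
  $H(P_{i+1}) \ge n^\kappa H(P_i)$ for all $i < m$, then
  \[ \sum_{i<j} |\cos(P_i,P_j)| \ll \frac{m^{3/2}}{\sqrt g} \,. \]
  The implied constant does not depend on~$m$.
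\end{proposition}

We use the following results. The \emph{index} at a point, with respect to weights~$(D_i)$, of a
function or section on a product of smooth curves is the least value of $\sum k_i/D_i$ over the
exponents~$(k_i)$ that occur in its Taylor expansion. An adelic line bundle is called \emph{nef} if
it is a uniform limit of nef hermitian models.
\begin{enumerate}[(a)]\addtolength{\itemsep}{1mm}
  \item (Roth's lemma~\cite[Lemma~6.3.7]{BG06}.) Let $0 \ne F \in \Qbar[x_1,\ldots,x_m]$ have partial
        degrees at most~$D_i$, let $0 < \vartheta \le \frac12$, and suppose that
        $D_{i+1} \le \vartheta D_i$ and $D_i h(\alpha_i) \ge \vartheta^{-1}(h(F) + 4mD_1)$ for all~$i$.
        Then $F$ has index at most $2m\vartheta^{1/2^{m-1}}$ at $(\alpha_1,\ldots,\alpha_m)$.
  \item (Siu's inequality~\cite[Theorem~2.2.15 and Example~2.2.33]{Laz04}.) For nef classes on a
        projective variety of dimension~$k$ we have $\vol(L_1 - L_2) \ge L_1^k - kL_1^{k-1}L_2$.
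  \item (Yuan.) Let $\bar L_1$, $\bar L_2$ be nef adelic line bundles on a smooth projective variety of
        dimension~$m$ over~$K$, with $L = L_1 - L_2$ big, and let $\varepsilon > 0$. Then for some
        $N \ge 1$ there is a nonzero section~$s$ of~$NL$ with
        \[ h(s) := \sum_v \log\sup\|s\|_v \le N\Bigl(\frac{\bar L_1^m \bar L_2}{\vol L} + \varepsilon\Bigr) \,. \]
        For hermitian models this is~\cite[Theorem~2.2]{Yua08} combined with Minkowski's theorem,
        as in~\cite[\S2.4 and~\S3]{Yua25}. The general case follows by uniform approximation.
  \item (Zhang~\cite[Theorem~1.10]{Zha95}.) If $\bar M$ is nef of positive degree on a curve and
        infinitely many algebraic points have $h_{\bar M} \le c$, then $\bar M^2 \le 2c \deg M$.
\end{enumerate}

Let $\bar\calH = x^*\calO(1)$, with the metric for which the section~$1$ has norm
$\max\{1,|x|_v\}^{-1}$. Both $\bar\calH$ and~$\bar\Theta$ are nef. Subscripts denote pull-backs from
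the factors of~$C^I$, for $I \subset \{1,\ldots,m\}$. We fix $\vartheta = n^{-O_m(1)}$ such that
$2mp^m\vartheta^{1/2^{m-1}} \le 1/(4mn)$.

\begin{lemma} \label{L:index}
  Let $s \ne 0$ be a section of $\sum D_i\calH_i + \sum_{i<j} E_{ij}\calP_{ij}$ on~$C^I$, where the
  coefficients are integers, the $D_i$ are positive, and $D_j \le \vartheta D_i$ for $i < j$.
  Let $(Q_i)$ be an algebraic point with $x(Q_i) \notin B \cup \{\infty\}$ and
  $D_i h(x(Q_i)) \ge \vartheta^{-1}(h(s) + 4m\max_j D_j)$ for all~$i$.
  Then $s$ has index at most $1/(4mn)$ at~$(Q_i)$ with respect to~$(D_i)$.
\end{lemma}

\begin{proof}
  Write $s = \phi \cdot \prod 1_i^{D_i} \prod \sigma_{ij}^{E_{ij}}$ with a rational function~$\phi$,
  and let $F$ be the norm of~$\phi$ under~$\mu_p^I$. The divisors of the~$\sigma_{ij}$ cancel in the
  norm. So $F$ is a polynomial in the~$x_i$ with partial degrees at most $p^{\#I}D_i$, and it is a
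  multiple of~$s$ near~$(Q_i)$. By~\eqref{E:trace}, $|F|_v \le (\sup\|s\|_v)^{p^{\#I}}$ on the unit
  polydisk, whence $h(F) \le p^{\#I}h(s)$. Now apply~(a).
\end{proof}

Let $P_1, \ldots, P_m$ be as in the proposition, with $\kappa$ large in terms of $p$ and~$m$. Put
\[ T = H(P_m), \quad a_i = \bigl\lceil \sqrt{T/H(P_i)} \bigr\rceil, \quad
   q = \lceil 4\sqrt{gm} \rceil, \quad d_i = qa_i^2, \quad e_{ij} = \pm a_ia_j \,,
\]
with signs such that $e_{ij}\langle P_i,P_j \rangle \le 0$. Then $T \le a_i^2 H(P_i) \le 4T$ and
$d_{i+1} \le \vartheta d_i$. On~$C^m$ we consider
\[ \bar L = \sum_i d_i\bar\calH_i + \sum_{i<j} e_{ij}\bar\calP_{ij} \,. \]

\begin{lemma} \label{L:big}
  We have $\vol L \ge d_1 \cdots d_m$.
\end{lemma}

\begin{proof}
  For $0 \le t \le 1$ define classes on~$C^I$, with all indices running through~$I$, by
  \[ L_{I,t} = \sum d_i\calH_i + t\sum e_{ij}\calP_{ij}, \qquad
     L'_{I,t} = L_{I,t} + \frac{1}{4m}L_{I,0} \,.
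  \]
  Write $d_i' = (1 + \frac{1}{4m})d_i$ and $k = \#I$, and define $V(I)$ by
  $(L'_{I,t})^k = k!\,V(I)\prod_{i \in I} pd_i'$, with $V(\emptyset) = 1$.
  We first show by induction that
  \begin{equation} \label{E:V}
    V(I) \ge \tfrac12 V(I \setminus \{i\}) > 0 \qquad \text{for $i \in I$,}
  \end{equation}
  using a recursion of the kind known for matching polynomials~\cite{HL72}.
  The cohomology class of~$\calP$ is $-p$ times the $H^1 \otimes H^1$-component of the diagonal.
  So a monomial of degree~$k$ in the $\calH_i$ and~$\calP_{ij}$ vanishes unless it partitions~$I$
  into singletons, each contributing $\deg\calH = p$, and cycles. A cycle of length $l \ge 2$
  contributes $\pm 2g\,p^l$, because the identity of~$H^1$ has trace~$2g$.
  Sorting the monomials by the part containing~$i$ gives
  \[ V(I) \ge V(I \setminus \{i\})
        - \sum_{l \ge 2} \frac{g}{q^l} \sum_{(i_2,\ldots,i_l)} V(I \setminus \{i,i_2,\ldots,i_l\}) \,,
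  \]
  where the inner sum is over sequences of distinct elements of $I \setminus \{i\}$.
  (The factor~$2$ of~$2g$ is cancelled by the two orientations of the cycle, or by $1/2!$ if $l = 2$.)
  By induction and since $q \ge 4m$, the subtracted term is at most $V(I \setminus \{i\})$ times
  $g\sum_{l \ge 2} (2m)^{l-1}q^{-l} \le 4gm/q^2 \le \frac14$. This proves~\eqref{E:V}.

  By~\eqref{E:V}, $k\,(L'_{I,t})^{k-1} \cdot L_{I,0} \le 2k\,(L'_{I,t})^k$. So (b) shows that
  \begin{equation} \label{E:nefvol}
    \text{if $L'_{I,t}$ is nef, then} \quad
    \vol L_{I,t} \ge \tfrac12 (L'_{I,t})^k \ge \tfrac12 k! \prod_{i \in I} d_i \,.
  \end{equation}
  It remains to prove that $L'_{I,t}$ is nef for all~$t$. We use induction on~$k$; the case $k = 1$ is
  clear. Suppose first that $t$ is rational and $L_{I,t}$ is big, and let $Y \subset C^I$ be an
  irreducible curve over~$\Qbar$. If $Y$ lies in a fiber of some~$\pr_i$, then $L'_{I,t} \cdot Y \ge 0$,
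  because $L'_{I,t}$ is numerically $L'_{I \setminus \{i\},t}$ on this fiber. Otherwise $Y$ has points
  all of whose coordinates have arbitrarily large height. Take a nonzero section~$s$ of some
  multiple~$NL_{I,t}$. By Lemma~\ref{L:index}, a derivative of~$s$ of some order~$(k_i)$ with
  $\sum k_i/(Nd_i) \le 1/(4mn)$ does not vanish identically on~$Y$. If $(k_i)$ is minimal, this
  derivative is a nonzero section of $NL_{I,t} + \sum k_i\pr_i^*\Omega^1_C$ on~$Y$.
  Since $2g-2 \le n\deg\calH$, we obtain $L'_{I,t} \cdot Y \ge 0$ again.

  The set of $t \in [0,1]$ for which $L_{I,t}$ is big is open and contains~$0$. On this set $L'_{I,t}$
  is nef, by the above and density. By~\eqref{E:nefvol} and the continuity of the volume, the set is
  also closed. So it is all of~$[0,1]$.
\end{proof}

\begin{lemma} \label{L:section}
  Some multiple $NL$ has a section $s \ne 0$ with $h(s) \le Nn^{O_m(1)}a_1^2\Delta$.
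\end{lemma}

\begin{proof}
  Put $\bar M = q\bar\calH + p(m-1)\iota^*\bar\Theta$, $\;\bar M' = \sum a_i^2\bar M_i$, and
  $\bar L_2 = p(m-1)\sum a_i^2\iota_i^*\bar\Theta$. Then
  \[ \bar L_1 := \bar L + \bar L_2
       = \sum d_i\bar\calH_i + p\sum_{i<j} (a_i\iota_i \pm a_j\iota_j)^*\bar\Theta
  \]
  is nef. So are $\bar L_2$, $\bar M' - \bar L_2$ and $2\bar M' - \bar L_1$; the last one is $\bar L_1$
  with all signs reversed. Hence
  \[ \bar L_1^m\bar L_2 \le 2^m (\bar M')^{m+1}
       = 2^{m-1}(m+1)!\,(\deg M)^{m-1}\,\bar M^2 \prod_i a_i^2 \sum_i a_i^2 \,.
  \]
  By Lemma~\ref{L:naive}, the unramified points whose $x$-coordinate is a root of unity have
  $h_{\bar M} \ll mn^4\Delta$. So $\bar M^2 \le n^{O_m(1)}\Delta$ by~(d).
  Now use (c) and Lemma~\ref{L:big}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Vojta}]
  Let $s$ be as in Lemma~\ref{L:section} and write $\mathbf P = (P_1,\ldots,P_m)$.
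  Since $a_1^2\Delta \le 4n^{-\kappa}T$ and $\Delta \ge 1/n$, we have
  \begin{equation} \label{E:errors}
    h(s) + 4mNd_1 \le n^{O_m(1)-\kappa}NT \,.
  \end{equation}
  For large~$\kappa$, Lemma~\ref{L:naive} gives
  \begin{equation} \label{E:sizes}
    d_i\,h(x(P_i)) \asymp qT/n \qquad\text{and}\qquad 0 \le -d_i\sum_v \log R_v(P_i) \ll qT \,.
  \end{equation}
  So Lemma~\ref{L:index} applies at~$\mathbf P$, with $D_i = Nd_i$.

  Write $s = \phi\,s_0^N$ with $s_0 = \prod 1_i^{d_i}\prod \sigma_{ij}^{e_{ij}}$. This section of~$L$
  has neither a zero nor a pole at~$\mathbf P$. Expand $\phi$ in the variables $X_i = x_i - x(P_i)$.
  By slightly perturbing the weights~$1/d_i$ and rescaling, we find positive integer weights~$w_i$ for
  which a unique term $\alpha\prod X_i^{k_i}$ of~$\phi$ has least weight, and such that this term
  realizes the index. Thus $\alpha \in K^\times$ and $\sum k_i/(Nd_i) \le 1/n$. We claim that for all~$v$,
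  \begin{equation} \label{E:Cauchy}
    \log|\alpha|_v + N\log\|s_0(\mathbf P)\|_v + \sum_i k_i\log R_v(P_i)
      \le \log\sup\|s\|_v + \epsilon_v mNd_1 \,.
  \end{equation}
  Lift the polydisk $|X_i|_v < R_v(P_i)$ to a neighborhood of~$\mathbf P$. In it the locus $x_i = x_j$
  is connected or empty, and the graphs~$\Lambda_\tau$ are disjoint. So there are integers~$o_{ij}$ such
  that $s_1 = s_0\prod (x_i-x_j)^{o_{ij}}$ has no zeros or poles on the polydisk. Then $s = \psi\,s_1^N$
  with $\psi$ analytic. The unique term of least weight in~$\psi$ is $\alpha'\prod X_i^{k_i}$, where
  $\alpha' s_1(\mathbf P)^N = \alpha\,s_0(\mathbf P)^N$. The function
  $\Phi = \log\|s_1\|_v + \sum d_i\log^+|x_i|_v$ is harmonic in each variable, and $\log^+|x_i|_v$
  differs by at most~$\epsilon_v$ from its value at~$\mathbf P$.

  If $v$ is finite, then harmonic functions on open disks are constant. So $\Phi$ is constant, and
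  \eqref{E:Cauchy} is Cauchy's inequality for~$\psi$. If $v$ is infinite, we average $\log\|s\|_v$ over a
  torus $|X_i| = R_i < R_v(P_i)$. The mean of~$\Phi$ is~$\Phi(\mathbf P)$. The mean of~$\log|\psi|$ is
  at least $\log|\alpha'| + \sum k_i\log R_i$, by Jensen's inequality for the functions
  $\zeta \mapsto \zeta^{-\sum w_ik_i}\psi(\zeta^{w_1}X_1,\ldots,\zeta^{w_m}X_m)$ on the unit disk.
  Letting $R_i \to R_v(P_i)$ proves the claim.

  Now sum~\eqref{E:Cauchy} over~$v$. The product formula removes~$\alpha$, and \eqref{E:errors}
  and~\eqref{E:sizes} give $h_{\bar L}(\mathbf P) \ge -O(qT/n)$ for large~$\kappa$. On the other hand,
  \[ h_{\bar L}(\mathbf P) = \sum_i d_i\,h(x(P_i)) - (p-1)\sum_{i<j} a_ia_j|\langle P_i,P_j \rangle|
       \le O(mqT/n) - T\sum_{i<j} |\cos(P_i,P_j)| \,.
  \]
  So the sum of the cosines is $\ll mq/n \ll m^{3/2}/\sqrt g$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

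\section{Counting the points that map into a subgroup} \label{S:main}

We can now put the pieces together.

\begin{theorem} \label{T:main}
  Let $p$ be a prime and $A \ge 1$. There is a constant $c(p,A)$ with the following property.

  Let $C$ be a curve of genus $g \ge 2$ over an algebraically closed field~$k$ of characteristic zero,
  and let $C \to \PP^1$ be a cyclic cover of degree~$p$. Let $P_0 \in C(k)$ and let
  $\Gamma \subset J(k)$ be a subgroup of rank $r \le Ag$. Then at most $c(p,A)(r+1)$ unramified
  points~$P$ satisfy $[P-P_0] \in \Gamma$. In particular,
  \[ \#\{P \in C(k) : [P-P_0] \in \Gamma\} \le \frac{2g}{p-1} + 2 + c(p,A)(r+1) \,. \]
\end{theorem}

\begin{proof}
  If $g$ is bounded in terms of $p$ and~$A$, then so is~$r$, and the claim follows from~\eqref{E:YYZ}.
  So we may assume that $g$, and hence~$n$, is large in terms of $p$ and~$A$.

  It suffices to bound the size of a finite set of unramified points of the given kind. Spread out the
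  cover, these points and~$P_0$ over a finitely generated $\Qbar$-algebra, and specialize at a closed
  point where the curve stays smooth and the points stay distinct and unramified. Linear relations
  in the Jacobian persist, so we may assume $k = \Qbar$. Discard the fiber $x = \infty$ and keep at most one
  point from each other fiber. We obtain a set~$\Sigma$ as in Section~\ref{S:notation} such that
  $\iota(\Sigma)$ spans a real vector space of dimension at most $R = r+1 \le 2Ag$.
  We have to show that $\#\Sigma \ll_A R$.

  For any $N$ points of~$\Sigma$ of positive height, the matrix of cosines is symmetric, with trace~$N$
  and rank at most~$R$. Cauchy-Schwarz for its eigenvalues gives
  \begin{equation} \label{E:Welch}
    \sum_{P,Q} \cos^2(P,Q) \ge N^2/R \,.
  \end{equation}
  By Proposition~\ref{P:small} there is $t_0 \gg \Delta$ such that fewer than~$m_0$ points of~$\Sigma$
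  have height less than~$t_0$. We distribute the others among the sets
  \[ \Sigma_i = \{P \in \Sigma : n^{i/2}t_0 \le H(P) < n^{(i+1)/2}t_0\}, \qquad i \ge 0 \,. \]
  As $R \ll An$ and $n$ is large, $Rn^{-9/8}$ is as small as we wish. So Proposition~\ref{P:window}
  and~\eqref{E:Welch} imply
  \begin{equation} \label{E:onewindow}
    \#\Sigma_i \ll R \qquad\text{and then}\qquad \sum_{P,Q \in \Sigma_i} \cos^2(P,Q) \ll \#\Sigma_i \,.
  \end{equation}

  Let $m \ge 2$ be an integer, to be chosen in terms of $p$ and~$A$, and let
  $\kappa = \max\{\kappa(p,2), \kappa(p,m)\}$. Take an integer $L = L(p,m) \ge 2\kappa + 1$ with
  $n^{L/2}t_0 \ge n^\kappa\Delta$. The sets $\Sigma_i$ with $i < L$ contain $O(LR)$ points in total.
  Let $\Sigma'$ be the union of the~$\Sigma_i$ with $i \ge L$ in one residue class modulo~$L$, and
  suppose $N = \#\Sigma' > 0$. For $P, Q \in \Sigma'$ put $f(P,Q) = |\cos(P,Q)|$ if $P$ and~$Q$ lie in
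  different sets~$\Sigma_i$, and $f(P,Q) = 0$ otherwise. Proposition~\ref{P:Vojta} for two points gives
  $f \ll g^{-1/2}$.

  Choose $P_1, \ldots, P_m \in \Sigma'$ independently and uniformly at random. By~\eqref{E:onewindow},
  the probability that two of them lie in the same~$\Sigma_i$ is $O(m^2R/N)$. If this does not happen,
  then Proposition~\ref{P:Vojta} applies to them after reordering. Averaging over the pairs, we find
  \[ \EE f(P_1,P_2) \ll \frac{1}{\sqrt g}\Bigl(\frac{1}{\sqrt m} + \frac{m^2R}{N}\Bigr) \,. \]
  Together with \eqref{E:Welch}, \eqref{E:onewindow} and $R \le 2Ag$, this gives
  \[ 1 \le R\,\EE\cos^2(P_1,P_2) \ll \frac RN + \frac{R}{\sqrt g}\,\EE f(P_1,P_2)
       \ll \frac{A}{\sqrt m} + \frac{Am^2R}{N} \,.
  \]
  The implied constant does not depend on~$m$. So we can take $m$ to be a large multiple of~$A^2$ and
  conclude that $N \ll_A R$. Adding over the $L$ residue classes finishes the proof.
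\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A bound for rational points in terms of the rank alone} \label{S:ratpts}

We return to hyperelliptic curves over number fields.

\begin{theorem} \label{T:ratpts}
  Let $C$ be a hyperelliptic curve of genus $g \ge 2$ over a number field~$K$. Let $r$ be the rank
  of~$J(K)$ and let $w \le 2g+2$ be the number of $K$-rational Weierstrass points.
  \begin{enumerate}[\upshape(1)]
    \item If $r \le Ag$ with $A \ge 1$, then $\#C(K) \le w + c(2,A)(r+1)$.
    \item In all cases, $\#C(K) \le w + c \cdot 2^r$ with an absolute constant~$c$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We may assume that there is a point $P_0 \in C(K)$. Then (1) is Theorem~\ref{T:main} for
  $\Gamma = J(K)$, and it implies~(2) when $r \le g$. If $r > g$, then \eqref{E:YYZ} gives
  $\#C(K) \le 10^{13}r^8 \cdot 1.89^r \ll 2^r$.
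\end{proof}

Differences of Weierstrass points are $2$-torsion, so $w \le \#J(K)[2]$. This gives the following.

\begin{corollary}
  There is an absolute constant~$c$ such that $\#C(K) \le c \cdot \#\bigl(J(K)/2J(K)\bigr)$ for every
  hyperelliptic curve~$C$ of genus at least~$2$ over every number field~$K$.
\end{corollary}

Let $N(g,r)$ be the largest number of points on a complex hyperelliptic curve of genus~$g$ that
map into a subgroup of rank~$r$ of its Jacobian. Theorem~\ref{T:intro1} and Stoll's example show that
\[ 2r \le N(g,r) - (2g+2) \le c(A)(r+1) \qquad \text{for $r \le Ag$.} \]
We prove no linear bound when $r/g$ is unbounded, and we have to leave the following open.

\begin{question} \label{Q:sharp}
  Is $N(g,r) = 2g + 2r + O(1)$ for $r \le g$?
\end{question}

Our argument counts the points of small height and the points of very large height separately.
A positive answer would have to exclude that both sets span the same space, and
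Proposition~\ref{P:Vojta} says nothing about pairs in which one point has small height.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
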